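\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{Small circles on the sphere are not persistently nodal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a nonzero number in $(-1,1)$ is a zero of only finitely many associated Legendre functions $P_l^m$, with both $l$ and $m$ allowed to vary. Hence a circle on $S^2$ that is not a great circle lies in the nodal sets of eigenfunctions for only finitely many eigenvalues. This answers a question of Bourgain and Rudnick. It also proves the conjecture of Mangoubi and Weller Weiser that the harmonic functions vanishing on the cone $X_1^2+X_2^2=2X_3^2$ form a finite-dimensional space. We show further that, for large $l$ and all $m\le l-l^{0.53}$, the $m$th derivative of the Legendre polynomial $P_l$ is irreducible over $\Q$, apart from a possible factor $x$.
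\end{abstract}

\section{Introduction}

Let $P_l$ be the Legendre polynomial of degree $l$, and let $P_l^{(m)}$ be its $m$th derivative, $0\le m\le l$. Up to sign, the associated Legendre function is $P_l^m(x)=(1-x^2)^{m/2}P_l^{(m)}(x)$. The functions $P_l^m(\cos\theta)e^{\pm im\varphi}$ span the spherical harmonics of degree $l$ on $S^2$. We settle the following two problems.

\medskip\noindent\textbf{Nodal circles.}
Every great circle lies in the nodal sets of eigenfunctions with arbitrarily large eigenvalues. Bourgain and Rudnick \cite{BR} asked whether any circle of latitude other than the equator has this property. Toth and Zelditch \cite{TZ} also record the question as open.

\medskip\noindent\textbf{Harmonic functions on a cone.}
Mangoubi and Weller Weiser \cite[Conjectures 1 and $1'$]{MW} conjectured that the harmonic functions on the unit ball of $\R^3$ that vanish on the cone $X_1^2+X_2^2=2X_3^2$ form a finite-dimensional space. Equivalently, $P_l^{(m)}(1/\sqrt3)=0$ for only finitely many pairs $(l,m)$.

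\subsection*{Previous results}

For $m=0$, Deng \cite{D1} proved Stieltjes' conjecture that distinct Legendre polynomials have no common nonzero root. This settles the question on nodal circles for zonal harmonics only. Deng \cite{D2} then proved that $P_l$ is irreducible apart from a possible factor $x$. Independently, Kadets and Mangoubi \cite{KM} proved that a nonzero number is a root of only finitely many $P_l$.

For $x=1/\sqrt3$, Mangoubi and Weller Weiser \cite{MW} showed that $m$ must be even and that each $m$ admits at most one $l$. Greilhuber \cite{G} treated generic harmonic quadratic cones, which do not include this one.

The strongest results we know that are uniform in $m$ are due to Nguyen-Dang \cite{ND}. He proved irreducibility of $P_l^{(m)}$, apart from $x$, for $m=1$ and whenever $\fl{(l-m)/2}\ge\max(8m,M_0)$, with $M_0$ an absolute constant. This covers $m$ up to about $l/17$. He also showed that, for large $l$, the equation $P_l^{(m)}(1/\sqrt3)=0$ forces $23m>4(l-1)$. This leaves open the orders between about $0.17\,l$ and $0.82\,l$.

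\subsection*{New results}

\begin{theorem}\label{thm:finite}
For every $x\ne0$ there are only finitely many pairs $0\le m\le l$ with $P_l^{(m)}(x)=0$. For $|x|\ge\varepsilon>0$, the number of pairs is bounded in terms of $\varepsilon$ alone.
\end{theorem}

\begin{corollary}\label{cor:geom}
Let $D\ge3$ be odd and let $0<|x|<1$.
\begin{enumerate}
\item[(a)] Only finitely many Laplace eigenvalues of $S^{D-1}$ have a nonzero eigenfunction that vanishes on $\{X\in S^{D-1}:X_D=x\}$.
\item[(b)] The harmonic functions on the unit ball of $\R^D$ that vanish on the cone $X_D=x|X|$ form a finite-dimensional space of polynomials.
\end{enumerate}
\end{corollary}

For $D=3$, part (a) answers the question of Bourgain and Rudnick, and part (b) with $x=1/\sqrt3$ proves the conjecture of Mangoubi and Weller Weiser. Both parts fail for $D=4$, since the zonal harmonic $\sin(k\theta)/\sin\theta$ on $S^3$ vanishes at $\theta=\pi/3$ whenever $3\mid k$.

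\begin{theorem}\label{thm:irr}
There is an absolute constant $l_0$ with the following property. If $l\ge l_0$ and $0\le m\le l-l^{0.53}$, then $P_l^{(m)}(x)/x^\delta$ is irreducible over $\Q$, where $\delta\in\{0,1\}$ and $\delta\equiv l-m\pmod 2$.
\end{theorem}

Both theorems rest on a lower bound for the degree of a root.

\begin{proposition}\label{prop:degree}
There is an absolute constant $l_*$ with the following property. If $l\ge l_*$, $0\le m\le l-l^{0.53}$, and $x\ne0$ is a root of $P_l^{(m)}$, then
\[
[\Q(x^2):\Q]\ge\frac{l-m}{200\log 2l}.
\]
\end{proposition}

We do not compute $l_*$. In particular, we do not decide whether the known pairs $(2,0)$ and $(5,2)$ are the only ones for $x=1/\sqrt3$.

\subsection*{Method}

One step of our proof resembles the key idea of \cite{D1}. There, term-by-term integration produces an auxiliary polynomial. If a common root exists, the differential equation forces a cube to divide this polynomial, and an edge of its $2$-adic Newton polygon is too short to allow that.

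We attach an auxiliary polynomial $T$ to a single root. A differential equation gives
\[
T=Q^l(1-\kappa I),
\]
where $Q$ is quadratic, $I$ is a term-by-term integral and $\kappa$ is an algebraic number. If $\kappa$ were $p$-adically small, the power $Q^l$ would force an edge of the Newton polygon of $T$ to be longer than $\deg T$. So the edge-length argument bounds $|\kappa|_p$ from below, at every prime $p$. We also bound $\kappa$ from below at the real places. If the root has small degree, these bounds violate the product formula.

Comparing real and $p$-adic sizes is also the strategy of \cite{D2,ND}, where it is applied to a resultant. Two features let us reach almost all orders $m$. The edge-length bound gains a factor from the denominator of the root, and Lemma~\ref{lem:ordinary} removes many primes from the estimate. That lemma is in the spirit of the Lucas and Schur congruences.

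\section{The auxiliary polynomial}

In Sections 2--5 we fix $0\le m\le l-2$ and put
\[
n=l-m=2N+\delta,\qquad n'=l+m=2l-n,\qquad \Lambda=l(l+1),
\]
with $\delta\in\{0,1\}$. The polynomial $P_l^{(m)}$ has $n$ simple roots, all in $(-1,1)$. We write $P_l^{(m)}(x)=x^\delta G(x^2)$, where $G\in\Q[y]$ has degree $N$.

Define polynomials $c_k\in\Z[u]$ by
\[
Q(t)=1+ut-t^2,\qquad Q(t)^l=\sum_{k=0}^{2l}c_k(u)t^k .
\]
For $k\le l$, the leading term of $c_k$ is $\binom lk u^k$. Also $c_k(-u)=(-1)^kc_k(u)$. Comparing coefficients in $Q\,(Q^l)'=lQ'Q^l$ gives
\begin{equation}\label{eq:rec}
(k+1)c_{k+1}=(l-k)u\,c_k-(2l-k+1)c_{k-1},\qquad c_{-1}=0 .
\end{equation}

For $-1<x<1$ put
\[
u=\frac{2x}{\sqrt{1-x^2}},\qquad\text{so that}\qquad 1+\frac{u^2}4=\frac1{1-x^2}.
\]
(The variable $-u^2$ goes back to Holt; see \cite[\S2]{KM}.) With $w=\sqrt{1-x^2}$ we have $(x+w/t)^2-1=w^2t^{-2}Q(t)$. Raise this to the power $l$ and compare coefficients of $t^{-l-j}$. By the formulas of Taylor and Rodrigues,
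\begin{equation}\label{eq:dict}
c_{l-j}(u)=\frac{2^l\,l!}{(l+j)!}\,(1-x^2)^{(j-l)/2}P_l^{(j)}(x),\qquad 0\le j\le l .
\end{equation}
Thus the $n$ roots of $c_n$ are real, and they correspond to the roots of $P_l^{(m)}$.

Now fix a root $x\neq0$ of $P_l^{(m)}$ and the corresponding root $u\ne0$ of $c_n$. Write $c_k$ for $c_k(u)$, and put
\[
K=\Q(u),\qquad y=x^2=\frac{u^2}{u^2+4}\in K,\qquad d=[\Q(y):\Q]\le N .
\]
Define
\[
T(t)=\sum_{k<n}c_kt^k,\qquad \kappa=-(n'+1)c_{n-1},\qquad
I(t)=\int_0^t\frac{s^n\,ds}{Q(s)^{l+1}}\in K[[t]],
\]
where the integral is taken term by term.

\begin{lemma}\label{lem:aux}
We have $\kappa\ne0$ and
\begin{equation}\label{eq:aux}
QT'-lQ'T=-\kappa t^n,\qquad T=Q^l(1-\kappa I).
\end{equation}
\end{lemma}

\begin{proof}
Write $T=\sum T_kt^k$. The coefficient of $t^k$ in $QT'-lQ'T$ is
\[
(k+1)T_{k+1}-(l-k)uT_k+(2l-k+1)T_{k-1}.
\]
Since $c_n=0$, we have $T_k=c_k$ for all $k\le n$. So this coefficient vanishes for $k<n$, by \eqref{eq:rec}. It equals $-\kappa$ for $k=n$ and vanishes for $k>n$. This proves the first identity.

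It follows that $(T/Q^l)'=-\kappa t^nQ^{-l-1}$. Since $T(0)=Q(0)=1$, the second identity follows. If $\kappa=0$, then $T=Q^l$, which is impossible by degree.
\end{proof}

\section{Lower bounds at the primes}

Normalize the valuation and absolute value of $\overline{\Q}_p$ by $\nu_p(p)=1$ and $|p|_p=1/p$. Let $e_p$ be the least integer $e\ge0$ such that
\begin{equation}\label{eq:ep}
|\kappa|_p\ge\max(1,|u|_p)^{n+1}\,p^{-e}
\qquad\text{under every embedding }K\to\overline{\Q}_p .
\end{equation}

\begin{lemma}[Edge-length bound]\label{lem:edge}
For every prime $p$ we have $e_p\le\fl{\log_p2l}$.
\end{lemma}

\begin{proof}
Fix an embedding, and put $\rho=\max(1,|u|_p)$ and $e=\fl{\log_p2l}$. Suppose that $|\kappa|_p<\rho^{n+1}p^{-e}$.

In any integer power of $Q$, the coefficient of $t^j$ is an integer polynomial in $u$ of degree at most $j$. Its absolute value is therefore at most $\rho^j$. For $n<j\le2l$, the coefficient of $t^j$ in $\kappa I$ thus has absolute value at most
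\[
|\kappa|_p\,\rho^{j-n-1}/|j|_p<\rho^j ,
\]
and for $j\le n$ it is zero. Since $Q^l-T=\kappa IQ^l$, we obtain
\begin{equation}\label{eq:close}
|c_j-T_j|_p<\rho^j\qquad(0\le j\le2l).
\end{equation}

The first edge of the Newton polygon of $Q^l$ ends at $j=2l$ if $\rho=1$, and at $j=l$ if $\rho>1$. At this endpoint $|c_j|_p=\rho^j$, because $c_{2l}=\pm1$ and $c_l$ is monic of degree $l$ in $u$. By \eqref{eq:close}, $|T_j|_p=\rho^j$ too. So the polygon of $T$ has an edge of length at least $l$. This contradicts $\deg T<n\le l$.
\end{proof}

Call a prime $p>\sqrt{2l}$ \emph{ordinary} if $|y|_p=|1-y|_p=1$ under every embedding $K\to\overline{\Q}_p$, and \emph{exceptional} otherwise. All these primes are odd, and they have $e_p\le1$.

To count the exceptional primes, put
\[
F(\alpha,\beta;z)=\sum_{k=0}^N(-1)^k\binom Nk\frac{(\alpha)_k}{(\beta)_k}z^k,
\qquad (\alpha)_k=\alpha(\alpha+1)\cdots(\alpha+k-1).
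\]
The polynomial $P_l^{(m)}$ is a multiple of the Gegenbauer polynomial $C_n^{m+1/2}$. By its classical expansions \cite[\S4.7]{Sz}, $G(y)$ is a nonzero constant multiple of each of
\begin{equation}\label{eq:hyp}
\begin{gathered}
F\bigl(l-N+\tfrac12,\ \delta+\tfrac12;\ y\bigr),\qquad
F\bigl(l-N+\tfrac12,\ m+1;\ 1-y\bigr),\\
y^NF\bigl(\tfrac12-N-\delta,\ \tfrac12-l;\ 1/y\bigr).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:exc}
The sum of $\log p$ over the exceptional primes is at most $3d\log2l$.
\end{lemma}

\begin{proof}
Let $p$ be exceptional. Under some embedding, one of $z=y$, $1-y$, $1/y$ has $\nu_p(z)>0$. Since $z$ has degree $d$ over $\Q$, we have $\nu_p(z)\ge1/d$. Let
\[
F(\alpha,\beta;z)=1+\sum_{k=1}^N f_kz^k=0
\]
be the corresponding equation from \eqref{eq:hyp}.

In all three cases, the numbers $2\beta+2i$ with $0\le i<N$ are nonzero integers of absolute value at most $2l<p^2$. Hence $\nu_p((\beta)_k)\le\lceil k/p\rceil$. Since $2\alpha\in\Z$, we also have $\nu_p((\alpha)_k)\ge\fl{k/p}$. Therefore $\nu_p(f_k)\ge-1$.

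Some $k\ge1$ must satisfy $\nu_p(f_k)+k\nu_p(z)\le0$. For this $k$ we have $\nu_p(f_k)=-1$ and $k\le d$. So $p$ divides $2\beta+2i$ for some $0\le i<d$. Over the three values of $\beta$ there are at most $3d$ such integers, and each has absolute value at most $2l$.
\end{proof}

For a prime $p>\sqrt{2l}$ put
\begin{equation}\label{eq:digits}
a=\fl{n/p},\qquad a'=\fl{n'/p},\qquad \lambda=\fl{l/p},\qquad \eta=a+a'-2\lambda .
\end{equation}
Since $n+n'=2l$, we have $\eta\in\{-1,0,1\}$. Also $a\le\lambda$ and $2\lambda<p$.

\begin{lemma}\label{lem:ordinary}
If $p$ is ordinary and $e_p=1$, then either $\eta=-1$, or $\eta=0$ and $a\ge2$.
\end{lemma}

\begin{proof}
Under every embedding, $u^2=4y/(1-y)$ and $u^2+4=4/(1-y)$ are units. Since $e_p=1$, some embedding has $|\kappa|_p<1$. Fix it, and reduce to the residue field $\overline{\mathbb F}_p$. There $\kappa=0$, $u\ne0$, and $Q$ has two distinct roots.

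Write $l=\lambda p+\mu$ with $0\le\mu<p$. By \eqref{eq:aux}, $T/Q^\mu$ has derivative zero, so it is a rational function of $t^p$. The orders of its finite poles are divisible by $p$ and are at most $\mu<p$. So it has no finite poles, and
\[
T=Q^\mu H(t^p)
\]
for a nonzero polynomial $H$. From $\deg T\le n-1$ we get
\begin{equation}\label{eq:degH}
\deg H\le\Bigl\lfloor\frac{n-1-2\mu}p\Bigr\rfloor
=-1-\Bigl\lfloor\frac{2\mu-n}p\Bigr\rfloor=2\lambda-a'-1=a-\eta-1 .
\end{equation}

Write $(1+u^ps-s^2)^\lambda=\sum_k b_ks^k$. Dividing the congruence $Q^l\equiv T\pmod{t^{n+1}}$ by $Q^\mu$ gives
\[
\sum_k b_kt^{pk}\equiv H(t^p)\pmod{t^{n+1}} .
\]
By \eqref{eq:degH}, it follows that $b_k=0$ whenever $a-\eta\le k\le a$.

Suppose that $\eta\ge0$. Then $b_a=0$. Since $b_0=1$, we have $a\ge1$. Hence $1\le\lambda<p$ and $b_1=\lambda u^p\ne0$. So $a\ge2$.

If $\eta=1$, then also $b_{a-1}=0$. As in \eqref{eq:rec},
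\[
(k+1)b_{k+1}=(\lambda-k)u^pb_k-(2\lambda-k+1)b_{k-1}.
\]
For $1\le k\le a-1$ we have $0<2\lambda-k+1<p$. Running the recurrence downwards gives $b_0=0$, a contradiction.
\end{proof}

Define two sets of primes,
\[
\mathcal E=\{p:\ \fl{n/p}\text{ is even and positive}\},\qquad
\mathcal O=\{p:\ n/2<p\le n,\ \fl{n'/p}\text{ is odd}\}.
\]
For a finite set $\mathcal S$ of primes, write $\vartheta(\mathcal S)=\sum_{p\in\mathcal S}\log p$.

\begin{lemma}\label{lem:upper}
If $n\ge2\sqrt{2l}$, then
\[
\sum_pe_p\log p\le\log\binom lN+\vartheta(\mathcal E)-\vartheta(\mathcal O)+\bigl(3d+\sqrt{2l}+1\bigr)\log2l .
\]
\end{lemma}

\begin{proof}
Put
\[
B=\frac{l!}{\fl{n/2}!\,\fl{n'/2}!}=(l-N)^\delta\binom lN .
\]
This is a positive integer, and $B\le l\binom lN$. For $p>\sqrt{2l}$, in the notation \eqref{eq:digits},
\[
\nu_p(B)=\lambda-\fl{a/2}-\fl{a'/2}.
\]
Note that $\eta=0$ exactly when $a$ and $a'$ have the same parity. Thus $\nu_p(B)=1$ if $\eta=-1$, and also if $a$ and $a'$ are both odd. In particular $\nu_p(B)=1$ for $p\in\mathcal O$, so
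\[
g_p:=\nu_p(B)+\mathbf 1_{\mathcal E}(p)-\mathbf 1_{\mathcal O}(p)\ge0\qquad(p>\sqrt{2l}).
\]

We claim that $e_p\le g_p$ for ordinary $p$. We may assume $e_p=1$ and apply Lemma~\ref{lem:ordinary}. In both of its cases $p\notin\mathcal O$. If $\eta=-1$, or if $\eta=0$ and $a$ is odd, then $\nu_p(B)=1$. If $\eta=0$ and $a\ge2$ is even, then $p\in\mathcal E$. This proves the claim.

For exceptional $p$ we have $e_p\le1\le g_p+1$. Each prime $p\le\sqrt{2l}$ has $e_p\log p\le\log2l$, by Lemma~\ref{lem:edge}. By hypothesis, every prime of $\mathcal O$ exceeds $\sqrt{2l}$. Summing over $p$ and using Lemma~\ref{lem:exc} gives the result.
\end{proof}

\section{The lower bound at the real places}

\begin{lemma}\label{lem:range}
We have $\Lambda(1-x^2)>(m+1)(m+2)$. Consequently $n>lx^2/2$.
\end{lemma}

\begin{proof}
By symmetry assume $u>0$. Suppose that $\Lambda(1-x^2)\le(m+1)(m+2)$. For $1\le k\le n-1$ we have $l-k\ge m+1$, so $\Lambda\le(l-k)(l-k+1)(1+u^2/4)$. This is the same as
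\begin{equation}\label{eq:forb}
4k(2l-k+1)\le(l-k)(l-k+1)u^2 .
\end{equation}
We show by induction that the ratios $r_k=c_k/c_{k-1}$ satisfy $kr_k\ge(l-k+1)u/2>0$ for $1\le k\le n$. This holds for $r_1=lu$. If it holds for some $k\le n-1$, then \eqref{eq:rec} and \eqref{eq:forb} give
\[
(k+1)r_{k+1}=(l-k)u-\frac{2l-k+1}{r_k}\ge(l-k)u-\frac{2k(2l-k+1)}{(l-k+1)u}\ge\frac{(l-k)u}2 .
\]
Hence $c_n>0$, a contradiction. This proves the first assertion.

It follows that $m+1<(l+1)\sqrt{1-x^2}\le(l+1)(1-x^2/2)$, which gives the second.
\end{proof}

\begin{lemma}\label{lem:real}
Under every embedding $K\to\mathbb C$, the number $u$ is real and
\[
|\kappa|\ge\binom lN\Bigl(1+\frac{u^2}4\Bigr)^{(l+1)/2}.
\]
\end{lemma}

\begin{proof}
Each conjugate of $u$ is a nonzero root of $c_n$. So it is real and comes from a nonzero root of $P_l^{(m)}$. It therefore suffices to prove the inequality for our arbitrary root $x$, and by symmetry we may take $x>0$.

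We use Sonin's classical monotonicity argument \cite[\S7.31]{Sz}. Put
\[
\psi(\xi)=\frac{2^l\,l!}{(l+m)!}(1-\xi^2)^{m/2}P_l^{(m)}(\xi),\qquad
\partial=(1-\xi^2)\frac d{d\xi},\qquad q(\xi)=\Lambda(1-\xi^2)-m^2 .
\]
The associated Legendre equation reads $\partial^2\psi+q\psi=0$. On $[0,x]$ the function $q$ decreases, and $q>1$ by Lemma~\ref{lem:range}. The function $S=\psi^2+(\partial\psi)^2/q$ satisfies
\[
\partial S=-(\partial\psi)^2\,\partial q/q^2\ge0
\]
there. Since $\psi(x)=0$, we get $(\partial\psi(x))^2=q(x)S(x)\ge S(0)$.

By \eqref{eq:dict} with $j=m$ and $j=m+1$,
\[
\partial\psi(x)=-(1-x^2)^{(l+1)/2}\kappa,\qquad \psi(0)=c_n(0),\qquad \partial\psi(0)=(n'+1)c_{n-1}(0).
\]
One of $n$ and $n-1$ equals $2N$, and $|c_{2N}(0)|=\binom lN$. Also $q(0)\le(n'+1)^2$. Hence $S(0)\ge\binom lN^2$, and the lemma follows.
\end{proof}

\section{The degree of a root}

Put $\gamma=\frac12\log\frac54$, so that $0.1115<\gamma<0.1116$.

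\begin{lemma}\label{lem:lower}
We have $\displaystyle\sum_pe_p\log p\ge\log\binom lN+\gamma\min(l,5n)$.
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle_p$ and $\langle\cdot\rangle_\infty$ denote averages over the embeddings of $K$ into $\overline{\Q}_p$ and $\mathbb C$, respectively. For $z\in K^\times$, the product formula says
\[
\langle\log|z|\rangle_\infty+\sum_p\langle\log|z|_p\rangle_p=0 .
\]
Put $h=\sum_p\langle\log\max(1,|u|_p)\rangle_p\ge0$. Since $u\ne0$, the product formula gives $\langle\log|u|\rangle_\infty\ge-h$.

For real $u$, the arithmetic--geometric mean inequality for $1,1,1,1,u^2$ gives
\[
1+u^2/4\ge\tfrac54|u|^{2/5}.
\]
Let $L=\min(l,5n)$. In Lemma~\ref{lem:real} we may lower the exponent $(l+1)/2$ to $L/2$. This gives
\[
\langle\log|\kappa|\rangle_\infty\ge\log\binom lN+\gamma L+\frac L5\langle\log|u|\rangle_\infty
\ge\log\binom lN+\gamma L-nh .
\]
On the other hand, \eqref{eq:ep} gives
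\[
\sum_p\langle\log|\kappa|_p\rangle_p\ge(n+1)h-\sum_pe_p\log p .
\]
The two left sides add up to zero, because $\kappa\ne0$. Since $h\ge0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
Let $l\to\infty$ with $n\ge l^{0.53}$. All error terms below are uniform in $m$ and $x$. We have $(\sqrt{2l}+1)\log2l=o(n)$, so Lemmas~\ref{lem:upper} and~\ref{lem:lower} give
\begin{equation}\label{eq:main}
3d\log2l\ge\gamma\min(l,5n)+\vartheta(\mathcal O)-\vartheta(\mathcal E)-o(n).
\end{equation}

By the prime number theorem,
\[
\sum_{\alpha n<p\le\beta n}\log p=(\beta-\alpha)n+o(n)
\]
uniformly for $0\le\alpha\le\beta\le1$. The set $\mathcal E$ consists of the primes in the intervals $\bigl(\frac n{2j+1},\frac n{2j}\bigr]$ with $j\ge1$. The intervals with $j>J$ lie in $(0,n/2J]$. Letting first $n$ and then $J$ tend to infinity, we get
\[
\frac{\vartheta(\mathcal E)}n\longrightarrow\sum_{j\ge1}\Bigl(\frac1{2j}-\frac1{2j+1}\Bigr)=1-\log2<0.307 .
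\]

Put $r=n'/n\ge1$, so that $l/n=(1+r)/2$. In each row of the following table, the set $U$ lies in $(\frac12,1]$, and $\fl{r/s}$ is odd for all $s\in U$. So every prime $p$ with $p/n\in U$ belongs to $\mathcal O$. Hence $\vartheta(\mathcal O)\ge|U|\,n-o(n)$, where $|U|$ is the length of $U$.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c}
\text{range of }r&U&|U|&\text{lower bound for }|U|+\gamma\min(\frac{1+r}2,5)\\ \hline
1\le r\le\frac32&(\frac r2,1]&1-\frac r2&\frac14+\gamma\\
\frac32\le r\le2&(\frac12,\frac r3]\cup(\frac r2,1]&\frac12-\frac r6&\frac16+\frac32\gamma\\
2\le r\le3&(\frac r4,\frac r3]&\frac r{12}&\frac16+\frac32\gamma\\
3\le r\le5&(\frac r6,\frac r5]&\frac r{30}&\frac1{10}+2\gamma\\
r\ge5&\emptyset&0&3\gamma
\end{array}
\]
In the second row the minimum is at $r=2$, because $\gamma/2<1/6$. Every entry in the last column exceeds $0.323$. Thus \eqref{eq:main} gives
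\[
3d\log2l\ge(0.323-0.307-o(1))\,n\ge0.015\,n
\]
for large $l$. This is the required bound.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:irr}]
We find a large irreducible factor by the standard device of a single long Newton edge; compare \cite{ND}.

Baker, Harman and Pintz \cite{BHP} proved that $[Y-Y^{0.525},Y]$ contains a prime for all large $Y$. The odd number $M=2l-2N+1$ satisfies $l<M<2l$. So for large $l$ there is a prime $p$ with $M\le p\le M+O(l^{0.525})$. Write $p=2l-2k+1$. Then
\[
0\le N-k=O(l^{0.525}).
\]
Since $n\ge l^{0.53}$, for large $l$ we have
\begin{equation}\label{eq:k}
N-k<\frac n{200\log2l}\qquad\text{and}\qquad 2k>N .
\end{equation}

By the third expansion in \eqref{eq:hyp}, the reciprocals of the roots of $G$ are the roots of
\[
\sum_{j=0}^Nf_jz^j,\qquad f_j=(-1)^j\binom Nj\prod_{i=0}^{j-1}\frac{2N+2\delta-1-2i}{2l-1-2i}.
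\]
The numerators are positive integers at most $n<p$, and $p\nmid\binom Nj$. The denominators are positive and less than $2p$, and they equal $p$ only for $i=k-1$. Hence $\nu_p(f_j)=0$ for $j<k$ and $\nu_p(f_j)=-1$ for $j\ge k$.

The Newton polygon therefore has an edge from $(0,0)$ to $(k,-1)$. So $G$ has a root $y_0\in\overline{\Q}_p$ with $\nu_p(y_0)=-1/k$, and $y_0$ has degree at least $k$ over $\Q$. Any other irreducible factor of $G$ would have degree at most $N-k$. This is impossible by \eqref{eq:k} and Proposition~\ref{prop:degree}. Thus $G$ is irreducible.

The degree of $\sqrt{y_0}$ over $\Q$ is now $N$ or $2N$. Its valuation is $-1/(2k)$, so its degree is at least $2k>N$. Hence $G(x^2)$ is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Suppose that $x\ne0$ and $P_l^{(m)}(x)=0$. Then $x$ is real and algebraic, and $m\le l-2$. By Lemma~\ref{lem:range}, $l-m>lx^2/2$. For large $l$ this exceeds $l^{0.53}$, so Proposition~\ref{prop:degree} gives
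\[
[\Q(x^2):\Q]\ge\frac{lx^2}{400\log2l}.
\]
The left side does not depend on $l$. Hence $l$ is bounded, and there are only finitely many pairs.

Now let $|x|\ge\varepsilon$. If $l$ exceeds a bound depending only on $\varepsilon$, then Theorem~\ref{thm:irr} applies in the same way. So $G$ is a constant multiple of the minimal polynomial of $x^2$. Thus $x$ determines $N$, which leaves two choices for $n$. It also determines the sum of the roots of $G$, which equals $n(n-1)/(4l-2)$ by \eqref{eq:hyp}. So $x$ and $n$ determine $l$. There are therefore at most two pairs with $l$ beyond this bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geom}]
(a) Write $D=2s+3$, and write points of $S^{D-1}$ as $(\omega\sin\theta,\cos\theta)$ with $\omega\in S^{D-2}$. By separation of variables, every spherical harmonic of degree $k$ has the form
\[
\sum_{j=0}^k(\sin\theta)^j\,C_{k-j}^{\,j+s+1/2}(\cos\theta)\,Y_j(\omega),
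\]
where $Y_j$ is a spherical harmonic of degree $j$ on $S^{D-2}$. The Gegenbauer polynomial here is a nonzero multiple of $P_{k+s}^{(j+s)}$.

The $Y_j$ are mutually orthogonal. So if the sum is not identically zero but vanishes where $\cos\theta=x$, then $P_{k+s}^{(j+s)}(x)=0$ for some $j\le k$. By Theorem~\ref{thm:finite}, $k$ is bounded.

(b) Expand a harmonic function on the ball as $f=\sum_kf_k$, with $f_k$ a homogeneous harmonic polynomial of degree $k$. Suppose that $f$ vanishes on the cone, and let $X$ be a unit vector on it. Then $\sum_kt^kf_k(X)=0$ for $0\le t<1$, so $f_k(X)=0$ for all $k$. By (a), $f_k=0$ for all $k$ beyond a bound that depends only on $x$ and $D$. Hence $f$ is a polynomial of bounded degree.
\end{proof}

\end{document}
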